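\documentclass[12pt,a4paper]{amsart}
\usepackage[top=35mm, bottom=35mm, left=30mm, right=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ep}{\epsilon}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Aut}{\operatorname{Aut}}

\begin{document}

\title{Zero entropy transformations without smooth models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper concerns the smooth realization problem, which asks whether every ergodic transformation of finite entropy is isomorphic to a volume-preserving diffeomorphism of a compact manifold.

We prove that the answer is negative. A generic measure-preserving transformation is disjoint from all $C^{1+\alpha}$ maps of compact manifolds equipped with absolutely continuous invariant measures. Moreover, every aperiodic ergodic transformation of zero entropy, in particular every one with discrete spectrum, has an ergodic two-point extension which is not a factor of any such map.
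\end{abstract}

\subjclass[2020]{Primary 37A05, 37C40; Secondary 37A35}
\keywords{smooth realization, disjointness, complexity of names, discrete spectrum, two-point extensions, random codes}
\maketitle

\section{Introduction}

The question of which measure-preserving systems occur in smooth dynamics is as old as ergodic theory. It is usually traced back to von Neumann \cite{vN}.

Kushnirenko \cite{Ku} proved that a volume-preserving diffeomorphism of a compact manifold has finite entropy. There are further restrictions in low dimensions, for example those which Pesin's theory \cite{Pe} imposes on surfaces. In the other direction, many systems have been given smooth models by the method of Anosov and Katok \cite{AK}; see Foreman and Weiss \cite{FW} for a symbolic description of such systems and a discussion of the problem. Lind and Thouvenot \cite{LT} represented every ergodic transformation of finite entropy by a toral automorphism with a suitable invariant measure, and also by a homeomorphism of the torus preserving Lebesgue measure. The difficulty is to make the map and the measure smooth at the same time.

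\medskip

A natural place to look for an obstruction is the complexity of the names of a partition in the Hamming distance, introduced by Ferenczi \cite{Fer} and by Katok and Thouvenot \cite{KT}. This complexity is bounded exactly for systems with discrete spectrum. See \cite{Fer, HLTXY, VZP} for a single transformation, and Yu, Zhang and Zhang \cite{YZZ} for actions of amenable groups. At the other end of the scale, Katok and Thouvenot found zero entropy actions of $\Z^k$, $k\ge 2$, whose complexity grows too fast for a smooth action. Veprev \cite{Ve} showed that, for any infinite amenable group, the complexity of a generic action is not dominated by a given subexponential rate. For a single transformation, however, a smooth map may have exponential complexity, and the comparison of growth rates gives back only Kushnirenko's theorem.

This leaves the classical question. Is every ergodic transformation of finite entropy isomorphic to a diffeomorphism of some compact manifold with a smooth, or at least absolutely continuous, invariant measure?

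\medskip

We show that it is not. The failure is generic, and it occurs already among two-point extensions of systems with discrete spectrum. We know of no earlier obstruction, apart from infinite entropy, that applies to a single transformation in all dimensions.

\medskip

Let us fix the terminology. By a \emph{smooth system} we mean a triple $(M,\nu,T)$, where $M$ is a compact $C^\infty$ manifold, possibly with boundary, $T:M\to M$ is of class $C^{1+\alpha}$ for some $\alpha>0$, and $\nu$ is a $T$-invariant probability measure which is absolutely continuous with respect to volume. We do not require $T$ to be invertible or $\nu$ to be ergodic. A \emph{joining} of two systems is an invariant measure on their product which has the given measures as marginals. The systems are \emph{disjoint} if the product measure is their only joining. A nontrivial system is never disjoint from one of its extensions.

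\emph{Throughout the paper $(X,\mu)$ is a non-atomic standard probability space.} We write $\Aut(X,\mu)$ for the Polish group of its automorphisms with the weak topology. Let $\cC$ be the space of measurable functions $\phi:X\to\{\pm1\}$ with the complete separable metric $\mu(\phi\ne\phi')$. For $S\in\Aut(X,\mu)$ and $\phi\in\cC$, the \emph{two-point extension}
$$S_\phi(y,s)=(Sy,s\phi(y))$$
acts on $X\times\{\pm1\}$ and preserves the product of $\mu$ with the uniform measure. It has the same entropy as $S$.

\medskip

Here is our main result.

\begin{thm}\label{main}
The following statements hold.
\begin{enumerate}
\item There is a residual set of $S\in\Aut(X,\mu)$ each of which is disjoint from every smooth system.

\item Let $S\in\Aut(X,\mu)$ be ergodic and of zero entropy. Then there is a residual set of $\phi\in\cC$ for which $S_\phi$ is ergodic and is not a factor of any smooth system.
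\end{enumerate}
\end{thm}

Del Junco \cite{dJ} proved that the automorphisms disjoint from one given ergodic automorphism form a residual set. In Theorem \ref{main} a single residual set serves for all smooth systems.

\begin{cor}\label{cor}
Each of the following classes contains a transformation which is not a factor of any smooth system:
\begin{enumerate}
\item the weakly mixing transformations of rank one;
\item the ergodic two-point extensions of a given irrational rotation or odometer;
\item the mixing transformations of zero entropy;
\item the weakly mixing transformations of any given finite entropy.
\end{enumerate}
There is also an ergodic flow of zero entropy which is not isomorphic to any $C^{1+\alpha}$ flow on a compact manifold with an absolutely continuous invariant probability measure.
\end{cor}

\medskip

The obstruction involves many time scales at once. We choose a long hierarchy of codes, each a random subset of the concatenations of words of the previous one. A code of length $N$ has exponentially many words. To follow it, a smooth map has to store these words in details of exponentially small size, and its orbits have to be sensitive to such details. This sensitivity is measured by the least singular value of the linearized orbit equation. A determinant estimate shows that the sensitivities of an orbit at different scales have a bounded sum. So at most scales the map is unable to use the code, and this forces its orbits to be almost uncorrelated with the final word.

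Several ingredients are classical. The random codes go back to Shannon \cite{Sh}, and nested families of words with prescribed composition to Grillenberger \cite{Gr}. Counting smooth maps by their metric entropy is the method of Kolmogorov and Vitushkin, see \cite{KoT}. The linearized orbit equation is the usual tool of finite-time shadowing \cite{Pa}. The control of small eigenvalues by a logarithmic determinant is in the spirit of the work of Craig and Simon \cite{CS} on Jacobi matrices. Our proof uses the H\"older continuity of the derivative, and it does not cover maps which are merely $C^1$.

\medskip

In section 2 we construct a word which is almost uncorrelated with all maps of a bounded family. In section 3 we deduce Theorem \ref{main} and Corollary \ref{cor}.

\section{Smooth orbits and random codes}

\emph{In this section we fix a closed manifold $M$ of dimension $d$ embedded in a Euclidean space, a number $0<\alpha\le1$, and a nonempty family $\cT$ of maps $M\to M$ which is bounded in the $C^{1+\alpha}$ norm.} Let $m$ be the normalized volume of the induced Riemannian metric. The constants $C,C_1,C_2$ depend only on $M$, $\alpha$ and $\cT$, and $C$ may change from line to line. We give $M^n$ the Euclidean distance and write
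$$O^n_T(x)=(x,Tx,\dots,T^{n-1}x)\in M^n.$$
Our goal is the following theorem, in which no invariant measure appears.

\begin{thm}\label{word}
Let $k\ge2$ and $\ell\ge1$ be integers, and let $0<\ep\le\frac12$ and $\eta>0$. Let $\Psi_1,\dots,\Psi_k:M^\ell\to[-1,1]$ be Lipschitz functions with $\frac1k\sum_{a=1}^k\Psi_a\le\ep$. Then there is a word $b=b_0\cdots b_{K-1}$ over $\{1,\dots,k\}$ with the following property. For every $T\in\cT$ there is a Borel set $E\subset M$ with $m(E)<\eta$ such that, for all $x\in M$,
\begin{equation}\label{eq:word}
\frac1K\sum_{i=0}^{K-1}\Psi_{b_i}\big(O^\ell_T(T^{i\ell}x)\big)\le7\ep+\frac{\log k}{\ep}\cdot\frac1{K\ell}\sum_{n=0}^{K\ell-1}1_E(T^nx).
\end{equation}
\end{thm}

\medskip

We begin with the linearized orbit equation. Fix $\Lambda\ge2$ such that $\|D_xT\|\le\Lambda$ for all $T\in\cT$ and $x\in M$. Given $T\in\cT$, $x\in M$ and $n\ge2$, put $x_i=T^ix$, let $V_i$ be the tangent space at $x_i$, and let $A_i=D_{x_i}T$. Define $L=L_n(T,x)$ by
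\begin{equation}\label{eq:L}
L:\bigoplus_{i=0}^{n-1}V_i\to\bigoplus_{i=1}^{n-1}V_i,\qquad (Lv)_i=v_i-A_{i-1}v_{i-1}.
\end{equation}
Writing $\lambda_{\min}$ for the least eigenvalue, we set
$$s_n(T,x)=\min\big\{1,\lambda_{\min}(LL^*)^{1/2}\big\},\qquad\Delta_n(T,x)=\log\det(LL^*).$$
Both quantities are continuous in $x$.

\begin{lem}\label{basic}
With this notation:
\begin{enumerate}
\item $\Lambda^{-2n}I\le LL^*\le4\Lambda^2I$ and $0\le\Delta_n(T,x)\le Cn$.
\item If $i\ge0$, $n'\ge2$ and $i+n'\le n$, then $s_{n'}(T,T^ix)\ge s_n(T,x)$.
\item Every operator $L$ of the form \eqref{eq:L}, with arbitrary linear maps $A_i$, is onto, and the projection $\ker L\to V_0$ has Jacobian $\det(LL^*)^{-1/2}$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $Lv=L_0v_0+L_1(v_1,\dots,v_{n-1})$. The operator $L_1$ is block triangular with identities on the diagonal. Hence $\det L_1=1$ and $\|L_1^{-1}\|\le\sum_{i<n}\Lambda^i\le\Lambda^n$. Since $LL^*\ge L_1L_1^*$ and $\|L\|\le2\Lambda$, we obtain (1). The matrix $LL^*$ of a subsegment of the orbit is a principal submatrix of that of the whole segment, which gives (2).

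For (3) put $B=L_1^{-1}L_0$. The kernel of $L$ is parametrized by $v_0\mapsto(v_0,-Bv_0)$. The square of the Jacobian of this parametrization is $\det(I+B^*B)=\det(I+BB^*)=\det(LL^*)$.
\end{proof}

The next lemma says that along any one orbit the numbers $s_n$ can be exponentially small only at a bounded number of scales, on average.

\begin{lem}\label{budget}
There is $C_1$ with the following property. Let $n_0,n_1,\dots,n_J,N$ be positive integers, each dividing the next, with $n_0\ge2$ and $n_j\ge2^jn_{j-1}$ for $1\le j\le J$. Then, for all $T\in\cT$ and $x\in M$,
$$\sum_{j=1}^J\ \sum_{0\le i<N/n_j}\log\frac1{s_{n_j}(T,T^{in_j}x)}\le C_1N.$$
\end{lem}
\begin{proof}
We first show that, for $n,p\ge2$,
\begin{equation}\label{eq:step}
2\log\frac1{s_{pn}(T,x)}\le\sum_{i=0}^{p-1}\Delta_n(T,T^{in}x)-\Delta_{pn}(T,x)+C(n+p).
\end{equation}
Let $L=L_{pn}(T,x)$. Move the block rows numbered $n,2n,\dots,(p-1)n$ to the end, and write accordingly
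$$LL^*=\begin{pmatrix}G_1&B\\B^*&G_2\end{pmatrix},\qquad H=G_2-B^*G_1^{-1}B.$$
Here $G_1$ is block diagonal, and its blocks are the matrices $L_nL_n^*$ of the $p$ consecutive segments of length $n$. Therefore $\|G_1^{-1}\|\le\Lambda^{2n}$ and
$$\log\det H=\Delta_{pn}(T,x)-\sum_{i=0}^{p-1}\Delta_n(T,T^{in}x).$$
The Schur complement $H$ is positive definite, has size $d(p-1)$, and satisfies $H\le4\Lambda^2I$. Thus $\max\{1,\|H^{-1}\|\}\le(4\Lambda^2)^{dp}/\det H$. Moreover
$$(LL^*)^{-1}=\begin{pmatrix}G_1^{-1}&0\\0&0\end{pmatrix}+UH^{-1}U^*,\quad\text{where }U=\begin{pmatrix}-G_1^{-1}B\\I\end{pmatrix},$$
and $\|U\|\le e^{Cn}$. It follows that $s_{pn}(T,x)^{-2}\le e^{C(n+p)}/\det H$, which is \eqref{eq:step}.

Now put $D_j=\sum_{i<N/n_j}\Delta_{n_j}(T,T^{in_j}x)$. Apply \eqref{eq:step} to each segment of length $n_j$, with $n=n_{j-1}$, and add up. We find that twice the sum in the lemma is at most
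$$D_0-D_J+CN\sum_{j=1}^J\Big(\frac{n_{j-1}}{n_j}+\frac1{n_{j-1}}\Big).$$
The last sum is at most $2$, while $D_0\le CN$ and $D_J\ge0$ by Lemma \ref{basic}.
\end{proof}

Where $s_n$ is not too small, the distribution of the orbits is dominated by that of a map taken from a short list. The length of the list does not depend on how fast the derivative grows along the orbits.

\begin{lem}\label{net}
Let $\kappa=8d/\alpha^2$. There is $C_2$ such that for every sufficiently small $\sigma>0$ there is a finite set $\cT_\sigma\subset\cT$, with $\log|\cT_\sigma|\le\sigma^{-\kappa}$, which has the following property. For every $T\in\cT$ there is $T'\in\cT_\sigma$ such that
$$\int_{\{x:\,s_n(T,x)\ge\sigma\}}\Phi(O^n_T(x))\,dm(x)\le C_2\int_M\Phi(O^n_{T'}(y))\,dm(y)$$
whenever $2\le n\le\sigma^{-1/2}$, $\Phi:M^n\to(0,\infty)$, and $\log\Phi$ is $\sigma^{-1}$-Lipschitz.
\end{lem}
\begin{proof}
Put $\rho=\sigma^{2/\alpha}\le\sigma^2$. For a small constant $c>0$, record the value and the derivative of each map in $\cT$, with accuracy $c\rho^2$, at the points of a $c\rho^{2/\alpha}$-net of $M$. Two maps with the same record are at $C^1$ distance at most $\rho^2$. Let $\cT_\sigma$ contain one map for each record that occurs. Then
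$$\log|\cT_\sigma|\le C\rho^{-2d/\alpha}\log(1/\rho)\le\sigma^{-\kappa}$$
for small $\sigma$. Given $T\in\cT$, let $T'\in\cT_\sigma$ have the same record. We claim that if $s_n(T,x)\ge\sigma$ then
\begin{equation}\label{eq:balls}
m\{y:|O^n_T(y)-O^n_T(x)|\le2\rho\}\le C\,m\{y:|O^n_{T'}(y)-O^n_T(x)|\le\rho\}.
\end{equation}

Let $L=L_n(T,x)$ and $\Delta=\Delta_n(T,x)$, and let $R$ be either $T$ or $T'$. For $z\in\bigoplus_{i<n}V_i$ with $|z|\le8\rho$, define
$$F(z)_i=z_i-\exp_{x_i}^{-1}\big(R(\exp_{x_{i-1}}z_{i-1})\big),\qquad1\le i<n.$$
Then $F(z)=0$ if and only if $(\exp_{x_i}z_i)_{i<n}$ is an orbit of $R$. The derivative $DF(z)$ has the form \eqref{eq:L}, and $DF(z)-L$ has only one nonzero block diagonal, with blocks of norm at most $C(\rho^\alpha+\rho^2)$. Since $n\le\sigma^{-1/2}$ and $\sigma$ is small, we have
\begin{equation}\label{eq:close}
\|DF(z)-L\|\le C\sigma^2\le\frac{\sigma}{10dn},\qquad|F(0)|\le C\sqrt n\,\rho^2\le\frac{\sigma\rho}{10}.
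\end{equation}

Let $t\in\{\rho,4\rho\}$ and $\Gamma_t=\{z:|z|\le t,\ F(z)=0\}$. As $DF$ is onto, $\Gamma_t$ lies in a $d$-dimensional $C^1$ submanifold. Let $L^+$ be the right inverse of $L$ with range $(\ker L)^\perp$, so that $\|L^+\|\le1/\sigma$. By \eqref{eq:close}, the map $\Xi(z)=L^+(Lz-F(z))$ is $\frac1{10}$-Lipschitz and $|\Xi(0)|\le t/10$. For $a\in\ker L$ and $v\in(\ker L)^\perp$, the equation $F(a+v)=0$ is equivalent to $v=\Xi(a+v)$. If $|a|,|v|\le t$, then $|\Xi(a+v)|\le t/2$. By the contraction principle, for each $|a|\le t$ there is exactly one solution $v=g(a)$ with $|v|\le t$. Moreover $|g(a)|\le t/2$ and $g$ is $\frac19$-Lipschitz. So $\Gamma_t$ is contained in the graph of $g$ over $|a|\le t$ and contains the graph over $|a|\le t/2$. Its $d$-dimensional volume therefore lies between $C^{-1}\rho^d$ and $C\rho^d$.

The operator $L$ has $d(n-1)$ singular values, all at least $\sigma$. By \eqref{eq:close}, the ratio of each singular value of $DF(z)$ to the corresponding one of $L$ differs from $1$ by at most $1/(10dn)$. Hence Lemma \ref{basic}(3) shows that the projection $z\mapsto z_0$ has Jacobian between $\frac12e^{-\Delta/2}$ and $2e^{-\Delta/2}$ on $\Gamma_t$. This projection is injective on $\Gamma_t$, because an orbit is determined by its first point. By the area formula,
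\begin{equation}\label{eq:volume}
C^{-1}\rho^de^{-\Delta/2}\le m\{\exp_{x}z_0:z\in\Gamma_t\}\le C\rho^de^{-\Delta/2}.
\end{equation}
For nearby points of $M$, the Riemannian distance lies between the Euclidean distance and twice that distance. So \eqref{eq:balls} follows from the upper bound in \eqref{eq:volume} for $R=T$, $t=4\rho$ and the lower bound for $R=T'$, $t=\rho$.

Finally, take a maximal subset of $\{O^n_T(x):s_n(T,x)\ge\sigma\}$ whose points are at distances greater than $2\rho$ from each other. The closed balls of radius $2\rho$ about its points cover this set, and the closed balls of radius $\rho$ are disjoint. On each of these balls $\Phi$ differs from its value at the centre by a factor of at most $e^{2\rho/\sigma}\le2$. We multiply \eqref{eq:balls} by the value of $\Phi$ at the centre and sum over the centres.
\end{proof}

We can now construct the word.

\begin{proof}[Proof of Theorem \ref{word}]
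Put $h=(\log k)/\ell$ and $\tau=\ep^2/\ell$, so that $\tau<h$. Let $r=\tau/(2\kappa)$. Choose integers $P\ge h/\tau$ and $J\ge C_1P^2/r$, and set
$$\delta=\frac{h-\tau}{J},\qquad\gamma=\frac{\tau}{4J}.$$

\medskip
\noindent\emph{Step 1. The codes.}
For $0\le j\le J$ we shall choose a multiple $N_j$ of $\ell$, a set $W_j$ of words of length $N_j/\ell$ over $\{1,\dots,k\}$ with
\begin{equation}\label{eq:size}
|W_j|=\big\lceil e^{(h-j\delta)N_j}\big\rceil\ge e^{\tau N_j},
\end{equation}
and a finite set $\cQ_j$ of predictors of level $j$. Here a \emph{predictor of level $j$} is a function $q:W_j\times M^{N_j}\to(0,1]$ such that $\sum_{c\in W_j}q(c,u)\le1$ for all $u$, and $\log q(c,\cdot)$ is Lipschitz for all $c$.

Let $N_0=\ell$, $W_0=\{1,\dots,k\}$ and $\cQ_0=\{q_0\}$, where
$$q_0(a,u)=\frac{1+\ep\Psi_a(u)}{k(1+\ep^2)}.$$
This is a predictor by the assumption on the $\Psi_a$. Since $\log(1+t)\ge t-t^2$ for $|t|\le\frac12$, we have
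\begin{equation}\label{eq:q0}
\log q_0(a,u)\ge\ep\Psi_a(u)-(h+2\tau)\ell.
\end{equation}

Suppose that level $j-1$ has been constructed. Let $p$ be a large multiple of $|W_{j-1}|$, and put $N_j=pN_{j-1}$ and $\sigma_j=e^{-rN_j}$. For $q\in\cQ_{j-1}$, $c=c^1\cdots c^p\in W_{j-1}^p$ and $u=(u^1,\dots,u^p)\in(M^{N_{j-1}})^p$, write
$$\bar q(c,u)=\prod_{i=1}^pq(c^i,u^i).$$
Then $\sum_{c\in W_{j-1}^p}\bar q(c,u)\le1$, and the Lipschitz constant of $\log\bar q(c,\cdot)$ grows at most linearly in $p$. We take $p\ge2^j$ so large that these Lipschitz constants are at most $\sigma_j^{-1}$, that Lemma \ref{net} applies to $\sigma_j$, and that
\begin{equation}\label{eq:large}
2N_j\le\sigma_j^{-1/2},\qquad e^{\gamma N_j}\ge2,\qquad2C_2N_je^{-2\gamma N_j}<\eta/J.
\end{equation}

For a pair $(q,T')\in\cQ_{j-1}\times\cT_{\sigma_j}$ and a word $c\in W_{j-1}^p$, let
$$\pi(c)=\frac1{N_j}\sum_{i=1}^{N_j}\int_M\bar q\big(c,O^{N_j}_{T'}((T')^iy)\big)\,dm(y).$$
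Call $c$ \emph{heavy} for this pair if $\pi(c)>e^{\gamma N_j}|W_{j-1}|^{-p}$, and \emph{light} otherwise. Since $\sum_c\pi(c)\le1$, the proportion of heavy words in $W_{j-1}^p$ is at most $e^{-\gamma N_j}$.

Call $c$ \emph{balanced} if all elements of $W_{j-1}$ occur equally often among $c^1,\dots,c^p$. There are at most $(p+1)^{|W_{j-1}|}$ possible compositions, and the balanced one is the most frequent. So the proportion of balanced words is at least $(p+1)^{-|W_{j-1}|}$. Hence, for large $p$, there are more balanced words than \eqref{eq:size} requires, and for each pair at most a proportion $1/(2P)$ of them are heavy.

Choose $W_j$ uniformly at random among the sets of balanced words of the size \eqref{eq:size}. By Hoeffding's inequality for sampling without replacement \cite{Ho}, the probability that more than a proportion $1/P$ of $W_j$ is heavy for a given pair is at most $\exp(-e^{\tau N_j}/(2P^2))$. By Lemma \ref{net} and the choice of $r$, the number of pairs is at most $|\cQ_{j-1}|\exp(e^{\tau N_j/2})$. Thus, once $p$ is large enough, we can fix $W_j$ so that
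\begin{equation}\label{eq:heavy}
\text{for every pair, at most $|W_j|/P$ words of $W_j$ are heavy.}
\end{equation}

For each pair $(q,T')$ and each $c\in W_j$ define
\begin{equation}\label{eq:new}
Z(u)=\sum_{c'\in W_j\text{ light}}\bar q(c',u),\qquad q'(c,u)=\frac12\,\bar q(c,u)\Big(1+\frac{1_{\{c\text{ is light}\}}}{Z(u)}\Big).
\end{equation}
The function $Z$ is positive by \eqref{eq:heavy}, and $\log Z$ is $\sigma_j^{-1}$-Lipschitz. Since $\sum_{c\in W_j}q'(c,u)\le\frac12+\frac12$, the function $q'$ is a predictor of level $j$. Let $\cQ_j$ consist of these predictors. By \eqref{eq:size} we have $|W_j|\le2e^{-\delta N_j}|W_{j-1}|^p$, and so the definition of a light word gives
\begin{equation}\label{eq:Z}
\sum_{i=1}^{N_j}\int_MZ\big(O^{N_j}_{T'}((T')^iy)\big)\,dm(y)\le2N_je^{(\gamma-\delta)N_j}.
\end{equation}
This completes the construction of level $j$.

Let $b$ be a concatenation in which every word of $W_J$ is used exactly $P$ times. Denote its length by $K$, and put $N=K\ell=P|W_J|N_J$. Since all code words are balanced, for each $j$ the word $b$ is a concatenation of words of $W_j$ in which all of them occur equally often.

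\medskip
\noindent\emph{Step 2. The exceptional set.}
Fix $T\in\cT$, and let $T_j\in\cT_{\sigma_j}$ be the map given for $T$ by Lemma \ref{net}. Starting with $q_0$, let $Z_j$ and $q_j\in\cQ_j$ be the functions \eqref{eq:new} for the pair $(q_{j-1},T_j)$. From now on, heavy and light words of $W_j$ refer to this pair.

Let $E_j$ be the set of $x\in M$ such that, for some $1\le i\le N_j$,
$$s_{i+N_j}(T,x)\ge\sigma_j\quad\text{and}\quad Z_j\big(O^{N_j}_T(T^ix)\big)>e^{(3\gamma-\delta)N_j}.$$
For each $i$ apply Lemma \ref{net} with $n=i+N_j$, taking for $\Phi$ the function $Z_j$ of the last $N_j$ coordinates. Markov's inequality, \eqref{eq:Z} and \eqref{eq:large} give
$$m(E_j)\le2C_2N_je^{-2\gamma N_j}<\eta/J.$$
So $E=\bigcup_{j=1}^JE_j$ has $m(E)<\eta$.

\medskip
\noindent\emph{Step 3. Good blocks.}
Fix $x\in M$, and let $\theta=\frac1N\sum_{n<N}1_E(T^nx)$. Divide the time interval $[0,N)$ into consecutive \emph{$j$-blocks} of length $N_j$, and group them into consecutive \emph{$j$-windows} of length $PN_j$. A $j$-block $[t,t+N_j)$ carries the word $c=b_{t/\ell}\cdots b_{(t+N_j)/\ell-1}\in W_j$ and the orbit segment $u=O^{N_j}_T(T^tx)$. For $j\ge1$, call the block \emph{good} if $c$ is light and $Z_j(u)\le e^{(3\gamma-\delta)N_j}$. Let $\beta_j$ be the proportion of $j$-blocks which are not good. We claim that
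\begin{equation}\label{eq:bad}
\sum_{j=1}^J\beta_j\le J\Big(\frac3P+\theta\Big).
\end{equation}

By \eqref{eq:heavy}, at most a proportion $1/P$ of the $j$-blocks carry a heavy word. A proportion $1/P$ of them come first in their window. Call a $j$-window starting at time $t'$ \emph{irregular} if $s_{PN_j}(T,T^{t'}x)<\sigma_j$. Such a window contributes more than $rN_j$ to the sum in Lemma \ref{budget}, applied with $n_j=PN_j$. So the proportions of irregular $j$-windows, summed over $j$, are at most $C_1P/r\le J/P$.

Consider any remaining $j$-block $[t,t+N_j)$ which is not good. Then $Z_j(u)>e^{(3\gamma-\delta)N_j}$. For $1\le i\le N_j$ the interval $[t-i,t+N_j)$ lies in a window which is not irregular, and Lemma \ref{basic}(2) gives $s_{i+N_j}(T,T^{t-i}x)\ge\sigma_j$. Hence $T^{t-i}x\in E_j$. Thus the orbit stays in $E$ during the whole preceding block, and the proportion of such blocks is at most $\theta$. This proves \eqref{eq:bad}.

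\medskip
\noindent\emph{Step 4. The estimate.}
Let $I_j$ be the sum of $\log q_j(c,u)$ over all $j$-blocks. By \eqref{eq:new} and \eqref{eq:large}, on every $j$-block with $j\ge1$ we have
$$\log q_j(c,u)\ge\log\bar q_{j-1}(c,u)+\big(\delta\cdot1_{\{\text{the block is good}\}}-4\gamma\big)N_j.$$
So $I_j\ge I_{j-1}+(\delta-\delta\beta_j-4\gamma)N$. Recall that $J\delta=h-\tau$, $4\gamma J=\tau$ and $h/P\le\tau$. Summing over $j$ and using \eqref{eq:bad}, we obtain
$$I_J\ge I_0+(h-5\tau-h\theta)N.$$
On the other hand $I_J\le0$, because predictors are at most $1$. Together with \eqref{eq:q0} this gives
$$\ep\sum_{i=0}^{K-1}\Psi_{b_i}\big(O^\ell_T(T^{i\ell}x)\big)\le(7\tau+h\theta)N=(7\ep^2+\theta\log k)K,$$
which is \eqref{eq:word}.
\end{proof}

\section{Proof of Theorem \ref{main}}

We shall write the words of Theorem \ref{word} along Rokhlin towers and then apply Baire's theorem.

\medskip

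It is enough to consider closed manifolds. Indeed, if $M$ has a boundary, then $T$ extends to a $C^{1+\alpha}$ map from a neighbourhood $U$ of $M$ in its double $\widetilde M$ into $\widetilde M$. By folding along a collar we get a smooth map $\widetilde M\to U$ which is the identity on $M$. The composition is a $C^{1+\alpha}$ self-map of $\widetilde M$ which extends $T$ and preserves $\nu$.

There are countably many closed manifolds up to diffeomorphism. We fix an embedded representative $M$ of each. For each $M$ we also fix a countable family of Lipschitz functions $\psi:M\to[-1,1]$ which is closed under change of sign and dense in the unit ball of $C(M,\mathbb R)$. A \emph{test} is a tuple $(M,\cT,\psi,\ep,\eta)$, where $M$ and $\psi$ are as above, $0<\ep\le\frac12$ and $\eta>0$ are rational, and $\cT\ne\emptyset$ is the set of all self-maps of $M$ whose $C^{1+\alpha}$ norm is at most a given integer, for a given rational $\alpha\in(0,1]$. There are countably many tests. For each of them we put $k=\lceil4/\ep^2\rceil$.

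We say that a smooth system $(M,\nu,T)$ \emph{fits} the test if $T\in\cT$ and
$$\nu(E)\le\ep^2/\log k\quad\text{whenever }m(E)<\eta.$$
Since $\nu$ is absolutely continuous, a smooth system on $M$ fits some test with any prescribed $\psi$ and $\ep$.

\begin{lem}\label{tower}
Fix a test and functions $\Psi_1,\dots,\Psi_k$ as in Theorem \ref{word}. Let $b$ be the resulting word, and let $N=K\ell$. Let $\lambda$ be a joining of an automorphism $S$ of a probability space $Y$ with a smooth system $(M,\nu,T)$ which fits the test. If $D\subset Y$ and the sets $D,SD,\dots,S^{N-1}D$ are disjoint, then
$$\int_{D\times M}\ell\sum_{i=0}^{K-1}\Psi_{b_i}\big(O^\ell_T(T^{i\ell}x)\big)\,d\lambda(y,x)\le8\ep.$$
\end{lem}
\begin{proof}
Since $S$ is invertible and $\lambda$ is invariant, every bounded measurable function $G$ satisfies
\begin{equation}\label{eq:levels}
\int_{D\times M}G(S^ny,T^nx)\,d\lambda=\int_{S^nD\times M}G\,d\lambda.
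\end{equation}
By \eqref{eq:word}, the integrand in the lemma is at most $7\ep N+\ep^{-1}\log k\sum_{n<N}1_E(T^nx)$. We have $N\lambda(D\times M)\le1$. By \eqref{eq:levels}, the integral of $\sum_{n<N}1_E(T^nx)$ over $D\times M$ is at most $\nu(E)\le\ep^2/\log k$.
\end{proof}

The first statement of Theorem \ref{main} is the following result.

\begin{thm}\label{generic}
A generic element of $\Aut(X,\mu)$ is disjoint from all smooth systems.
\end{thm}
\begin{proof}
Let $A$ run over a countable dense subset of the measure algebra, and put $f=1_A-\mu(A)$. For each such $f$ and each test, let $\mathcal N$ be the set of $S\in\Aut(X,\mu)$ for which there are a smooth system fitting the test and a joining $\lambda$ of $S$ with it such that
\begin{equation}\label{eq:corr}
\int f(y)\psi(x)\,d\lambda(y,x)>11\ep.
\end{equation}
Suppose that $S$ lies in none of these countably many sets, and let $\lambda$ be a joining of $S$ with any smooth system. Letting $\ep\to0$ and changing the sign of $\psi$, we get $\int f(y)\psi(x)\,d\lambda=0$ for all our $f$ and $\psi$. So $\lambda$ is the product measure. It remains to show that each $\mathcal N$ is nowhere dense.

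Let $\mathcal U\subset\Aut(X,\mu)$ be open and nonempty, and choose an ergodic $S_0\in\mathcal U$. There is a finite partition $\xi=\{A_1,\dots,A_s\}$, with $f$ constant on its atoms, such that $\mathcal U$ contains every $S$ for which all the numbers $\mu(A_i\cap S^{-1}A_j)$ are close enough to $\mu(A_i\cap S_0^{-1}A_j)$.

Choose $y_1,\dots,y_k\in X$ independently with law $\mu$. Since $f$ has mean zero and $|f|\le1$, the quantity
\begin{equation}\label{eq:mean}
\frac1\ell\sum_{n=0}^{\ell-1}\Big|\frac1k\sum_{a=1}^kf(S_0^ny_a)\Big|
\end{equation}
has expectation at most $k^{-1/2}\le\ep/2$. So it is at most $\ep$ with probability at least $\frac12$. By the ergodic theorem, we can therefore fix a large $\ell$ and points $y_1,\dots,y_k$ with two properties. First, \eqref{eq:mean} is at most $\ep$. Second, in the $\xi$-name of length $\ell$ of each $y_a$, the frequencies of the letters $i$ and of the pairs $ij$ are as close as we wish to $\mu(A_i)$ and $\mu(A_i\cap S_0^{-1}A_j)$. The functions
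$$\Psi_a(x_0,\dots,x_{\ell-1})=\frac1\ell\sum_{n=0}^{\ell-1}f(S_0^ny_a)\psi(x_n)$$
then satisfy the assumptions of Theorem \ref{word}. Let $b$ be the resulting word, and let $w_0\cdots w_{N-1}$ be the concatenation of the names of $y_{b_0},\dots,y_{b_{K-1}}$. Whatever $b$ is, the cyclic word $w$ inherits the estimates on frequencies, with an additional error $O(1/\ell)$.

Modify $\xi$ on a set of small measure to get a partition $\{A'_1,\dots,A'_s\}$ in which $\mu(A'_i)$ is the frequency of $i$ in $w$. Cut its atoms into sets $D_0,\dots,D_{N-1}$ of measure $1/N$ with $D_n\subset A'_{w_n}$. Let $S_1$ be an automorphism which maps each $D_n$ onto $D_{n+1}$, with indices modulo $N$. Let $f'$ be the function whose value on $A'_i$ is the value of $f$ on $A_i$. If $\ell$ was large and the frequencies were close enough, then $S_1\in\mathcal U$ and $\|f-f'\|_1\le\ep$.

For every $S$ in some neighbourhood of $S_1$, the set $D=\bigcap_{n<N}S^{-n}D_n$ satisfies $N\mu(D)>1-\ep$. The sets $S^nD\subset D_n$, $0\le n<N$, are disjoint. If $\lambda$ joins such an $S$ with a smooth system fitting the test, then by \eqref{eq:levels} and Lemma \ref{tower},
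\begin{align*}
\int f(y)\psi(x)\,d\lambda&\le2\ep+\int_{D\times M}\sum_{n<N}f'(S^ny)\psi(T^nx)\,d\lambda\\
&=2\ep+\int_{D\times M}\ell\sum_{i<K}\Psi_{b_i}\big(O^\ell_T(T^{i\ell}x)\big)\,d\lambda\le10\ep.
\end{align*}
So this neighbourhood of $S_1$ does not meet $\mathcal N$.
\end{proof}

The second statement of Theorem \ref{main} is contained in the next result. A function $f$ on $X\times\{\pm1\}$ is called \emph{odd} if $f(y,-s)=-f(y,s)$.

\begin{thm}\label{extension}
Let $S\in\Aut(X,\mu)$ be ergodic and of zero entropy. For a generic $\phi\in\cC$ the following holds. If $\lambda$ is a joining of $S_\phi$ with a smooth system $(M,\nu,T)$, then all odd square-integrable functions are orthogonal to $L^2(M,\nu)$ in $L^2(\lambda)$.

For such $\phi$, the transformation $S_\phi$ is ergodic and is not a factor of any smooth system. It is weakly mixing if $S$ is.
\end{thm}
\begin{proof}
Let $F$ run over a countable dense subset of $\cC$, and put $f(y,s)=sF(y)$. These functions span a dense subspace of the odd functions. For each such $f$ and each test, let $\mathcal N$ be the set of $\phi\in\cC$ for which $S_\phi$ has a joining $\lambda$, with a smooth system fitting the test, such that $\int f\psi\,d\lambda>11\ep$. As in the previous proof, the first assertion will follow once we show that $\mathcal N$ is nowhere dense.

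By Rokhlin's lemma the coboundaries $g\cdot(g\circ S)$, $g\in\cC$, are dense in $\cC$. Fix $g$ and an integer $R\ge1/\ep$. We shall find $\phi'$ at distance at most $2/R$ from $g\cdot(g\circ S)$ which is not in the closure of $\mathcal N$.

By the \emph{$\ell$-name} of $y\in X$ we now mean the word $((gF)(S^ny))_{n<\ell}$. As $S$ has zero entropy, the Shannon--McMillan theorem gives sets $\mathcal V_\ell\subset\{\pm1\}^\ell$ with $\log|\mathcal V_\ell|=o(\ell)$ which contain the $\ell$-names of all points outside a set of measure at most $\ep$. Let $\ell$ be a multiple of $R$. Choose words $u^1,\dots,u^k\in\{\pm1\}^\ell$ which are constant on the consecutive intervals of length $R$, taking independent uniform signs on these intervals. For $a\ne a'$ and $v,v'\in\mathcal V_\ell$, Hoeffding's inequality shows that
\begin{equation}\label{eq:orth}
\Big|\frac1\ell\sum_{n<\ell}v_nu^a_n\,v'_nu^{a'}_n\Big|\le\frac1k
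\end{equation}
fails with probability at most $2\exp(-\ell/(2Rk^2))$. So, for large $\ell$, we can fix the words $u^a$ in such a way that all the inequalities \eqref{eq:orth} hold. Define the Lipschitz functions
$$\Psi_a(x_0,\dots,x_{\ell-1})=\max_{v\in\mathcal V_\ell}\Big|\frac1\ell\sum_{n<\ell}v_nu^a_n\psi(x_n)\Big|.$$
For any signs and any $v^1,\dots,v^k\in\mathcal V_\ell$, the sequence $(\frac1k\sum_a\pm v^a_nu^a_n)_{n<\ell}$ has mean square at most $2/k$, by \eqref{eq:orth}. The Cauchy--Schwarz inequality gives $\frac1k\sum_a\Psi_a\le(2/k)^{1/2}\le\ep$. Let $b$ be the word of Theorem \ref{word}, and let $w=w_0\cdots w_{N-1}$ be the concatenation $u^{b_0}\cdots u^{b_{K-1}}$.

By the strong form of Rokhlin's lemma \cite{Shi}, there is $D\subset X$ such that $D,SD,\dots,S^{N-1}D$ are disjoint, $N\mu(D)>1-1/R$, and $D$ is independent of the partition of $X$ by $N$-names. Let $g'=w_ng$ on $S^nD$ for $0\le n<N$, and let $g'=g$ outside the tower. Put $\phi'=g'\cdot(g'\circ S)$. This function can differ from $g\cdot(g\circ S)$ only outside the tower and on the levels $S^nD$ with $R\mid n+1$, hence on a set of measure at most $2/R$.

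For $\phi=\phi'$ and $y\in D$ we have
\begin{equation}\label{eq:name}
f(S_\phi^n(y,s))=s\,g'(y)\cdot w_n\,(gF)(S^ny),\qquad0\le n<N.
\end{equation}
For every $\phi$ in some neighbourhood of $\phi'$, the identities \eqref{eq:name} still hold for all $y\in D$ outside a set of measure $\ep/N$. Where they hold, we have for all $x\in M$
\begin{align*}
\sum_{n<N}f(S_\phi^n(y,s))\psi(T^nx)\le{}&\ell\sum_{i<K}\Psi_{b_i}\big(O^\ell_T(T^{i\ell}x)\big)\\
&+\ell\,\big|\{i<K:\text{the $\ell$-name of $S^{i\ell}y$ is not in }\mathcal V_\ell\}\big|.
\end{align*}
Let $\lambda$ join such an $S_\phi$ with a smooth system fitting the test, and integrate over $D\times\{\pm1\}\times M$. Both terms on the right are nonnegative. The first contributes at most $8\ep$ by Lemma \ref{tower}, and the second at most $\ep$ by the independence of $D$. The points where \eqref{eq:name} fails contribute at most $\ep$. The complement of the tower has measure less than $\ep$, and so \eqref{eq:levels} gives $\int f\psi\,d\lambda\le11\ep$. Thus $\mathcal N$ is nowhere dense.

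Now let $\phi$ have the stated orthogonality property. If $S_\phi$ were a factor of a smooth system, then in the graph joining the odd function $s$ would coincide with a function on $M$. It would then be orthogonal to itself, which is absurd.

Suppose that $f$ is an odd eigenfunction of $S_\phi$, with eigenvalue $\zeta$. Since $|f|$ is an invariant function on $X$, we may assume $|f|=1$. Let $t$ be uniform on $[0,1]$ and independent of $(y,s)$, and put $z=e^{it}f(y,s)$. The law of $z$ is absolutely continuous on the circle and invariant under the rotation by $\zeta$. The law of $((y,s),z)$ is a joining with this smooth system, and $\int f\bar z=\int_0^1e^{-it}\,dt\ne0$. This contradiction shows that there are no odd eigenfunctions. The odd functions and the functions of $y$ form complementary invariant subspaces, so every eigenfunction of $S_\phi$ is an eigenfunction of $S$. Hence $S_\phi$ is ergodic, and it is weakly mixing if $S$ is.
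\end{proof}

This completes the proof of Theorem \ref{main}.

\begin{proof}[Proof of Corollary \ref{cor}]
A generic automorphism is weakly mixing and of rank one, and hence of zero entropy; see for example \cite{Ka}. So (1) follows from Theorem \ref{generic}. Statement (2) is a special case of Theorem \ref{extension}.

For (3), apply Theorem \ref{extension} to a mixing automorphism $S$ of zero entropy, such as the time-one map of the horocycle flow of a compact hyperbolic surface. Then $S_\phi$ is weakly mixing. By Rudolph's theorem \cite{Ru}, a weakly mixing isometric extension of a mixing automorphism is mixing.

For (4), take the product of a transformation $S$ from (1) with a Bernoulli shift of the given entropy. It is weakly mixing and has $S$ as a factor. Finally, the suspension flow over $S$ with constant roof $1$ is ergodic and has zero entropy. Its time-one map has $S$ as a factor, and so it is not isomorphic to a smooth system.
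\end{proof}

\end{document}
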